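\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\title[Birth and Death Chains in Reversible Environments]{Law of Large Numbers and Optimal Speeds for Birth and Death Chains in Reversible Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every random walk on $\Z$ with bounded steps, in a translation invariant environment that evolves as a stationary reversible Markov chain, satisfies the strong law of large numbers. No mixing, monotonicity or ellipticity is assumed. For irreducible walks the speed is deterministic, and it vanishes unless the environment seen from the walker has an invariant law equivalent to equilibrium. We also show that a birth and death chain with nonnegative drift has speed between the harmonic and the arithmetic mean of that drift. The same bounds determine the extreme speeds obtainable by rearranging positive drifts along an axis of $\Z^d$, for every $d\geq 2$.
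\end{abstract}

\maketitle

\section{Introduction}

A birth and death chain $X$ on $\Z$ steps from $x$ to $x+1$ with probability $p_x$ and to $x-1$ otherwise. When $(p_x)$ has period $n$ the chain is called \textit{cyclic}, and its speed is
\begin{equation}\label{eqCyclic}
s=\lim_{t\to\infty}\frac{X_t}{t}=\sum_{i=1}^n(2p_i-1)\pi_i,
\end{equation}
where $\pi$ is the stationary law of $X$ modulo $n$. Holmes, Holroyd and Ram\'irez \cite{HHR23} asked how slow and how fast the chain can be made by rearranging the $p_i$. Raposo \cite{Rap26} proved their conjecture that the greedy ordering is the slowest; see also \cite{IZ26}.

These works rely on an explicit expression for $s$. No such expression is available if the probabilities keep being rearranged while the chain runs, or if the walker can move sideways onto a parallel line. In an infinite environment even the existence of the speed is then in question. We show that it follows from a single hypothesis, the reversibility of the dynamics of the environment. The walk itself need not be reversible in any sense.

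\begin{definition}\label{DefEnv}
A reversible environment consists of a standard Borel probability space $(\Omega,\mu)$, a bimeasurable bijection $\theta:\Omega\to\Omega$ preserving $\mu$, and a Markov kernel $P$ on $\Omega$ such that
\begin{equation*}
P(\theta\eta,\theta B)=P(\eta,B)\qquad\text{and}\qquad \mu(d\eta)P(\eta,d\eta')=\mu(d\eta')P(\eta',d\eta).
\end{equation*}
We write $(\eta_t)_{t\in\Z}$ for the stationary chain with kernel $P$ and marginal $\mu$.
\end{definition}

One should think of $\theta^x\eta_t$ as the environment at time $t$ seen from the site $x$. Frozen stationary environments correspond to $P=I$. Other examples are the symmetric exclusion and zero-range processes, Glauber and Kawasaki dynamics, and kinetically constrained lattice gases, each in any translation invariant reversible equilibrium.

\begin{definition}\label{DefWalk}
Let $R\geq1$ be an integer and let $\alpha_z:\Omega^2\to[0,1]$, $|z|\leq R$, be measurable functions with sum $1$. The associated walk starts at $X_0=0$. Given the environment, it is the Markov chain that jumps from $x$ to $x+z$ between times $t$ and $t+1$ with probability $\alpha_z(\theta^x\eta_t,\theta^x\eta_{t+1})$. Its local drift is
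\begin{equation*}
b(\eta):=\int P(\eta,d\eta')\sum_z z\,\alpha_z(\eta,\eta').
\end{equation*}
The walk is a birth and death chain if $\alpha_1=p(\eta)$ and $\alpha_{-1}=1-p(\eta)$ for some $p:\Omega\to(0,1)$. In this case $b=2p-1$.
\end{definition}

Walks in continuous time with bounded rates and bounded jumps reduce to this setting when observed at the rings of a Poisson clock. The role of $X$ modulo $n$ is played by the \textit{environment seen from the walker} $\xi_t:=\theta^{X_t}\eta_t$, as in \cite{Koz85}. This is a Markov chain, with kernel
\begin{equation*}
\Pi f(\eta)=\int P(\eta,d\eta')\sum_z\alpha_z(\eta,\eta')f(\theta^z\eta').
\end{equation*}
We call the walk \textit{irreducible} if $\Pi\one_B\geq\one_B$ almost everywhere implies $\mu(B)\in\{0,1\}$. This is a weak requirement. Write $Uf=f\circ\theta$. For a birth and death chain such a set satisfies $PU^{\pm1}\one_B\geq\one_B$. Integrating shows that equality holds, so $U\one_B=P\one_B=U^{-1}\one_B$. Thus ergodicity of $\theta^2$ suffices, as does ergodicity of $\theta$ when $P=I$.

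For $P=I$ the law of large numbers is classical \cite{Sol75,Ali99}; see \cite{Bre09} for bounded steps. In dynamic environments it has been proved under uniform mixing conditions \cite{AHR11,RV13,BV16}, for small perturbations under a spectral gap \cite{ABF16}, and for nearest neighbor walks under fast polynomial decay of correlations \cite{BHT20}. Environments with a conservation law mix too slowly for these results and have required separate arguments. For the symmetric exclusion process, monotonicity in the density gives the law of large numbers except possibly at one critical density \cite{HKT20,CKR24}; see \cite{CP26} for environments with drift. Some hypothesis is needed, since \cite{BHT20} constructs a space-time ergodic environment in which the speed does not exist. Our main result is the following.

\begin{theorem}[Reversibility gives a speed]\label{TheoremLLN}
For every walk in a reversible environment, the limit $s:=\lim_{t\to\infty}X_t/t$ exists almost surely. If the walk is irreducible, then $s$ is deterministic and exactly one of the following holds.
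\begin{enumerate}[(i)]
\item The kernel $\Pi$ has an invariant probability measure $\pi\,d\mu$ with $\pi>0$ almost everywhere, and $s=\int b\,\pi\,d\mu$.
\item The kernel $\Pi$ has no invariant probability measure absolutely continuous with respect to $\mu$, and $s=0$.
\end{enumerate}
\end{theorem}

In particular, formula (\ref{eqCyclic}) extends to every irreducible walk with nonzero speed. The existence of an absolutely continuous invariant law is usually derived from mixing, as in \cite{BV16}, while here it is forced by the motion of the walker. The theorem applies to all the particle systems listed above at all values of their parameters, whether or not they are attractive and however slowly they relax. Case (ii) occurs, for instance, in the transient regime with zero speed of \cite{Sol75}.

The proof also gives an inequality whose constants do not depend on the environment. It says that a walk which is slow on one time scale remains slow on all longer ones. Let $M_t:=\max_{0\leq u\leq t}X_u$.

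\begin{theorem}[Once slow, always slow]\label{TheoremSlow}
For every walk in a reversible environment and all integers $1\leq\ell\leq T$,
\begin{equation*}
\Big(\frac{\E M_T}{RT}\Big)^2\leq\frac{2}{\ell}+8\sqrt{\frac{R\,\E M_\ell}{\ell}}.
\end{equation*}
Consequently, suppose that a family of irreducible walks has a common $R$, and that the law of $(X_1,\dots,X_\ell)$ depends continuously on a parameter for each $\ell$. Then the speed is continuous at each of its zeros.
\end{theorem}

We now return to the rearrangement problem, which we can pose in any dimension.

\begin{definition}
Let $(b_x)_{x\in\Z^d}$ be a stationary ergodic field with $|b_x|<1/d$. The axial walk on $\Z^d$ jumps from $x$ to $x\pm e_1$ with probability $\frac1{2d}\pm\frac{b_x}{2}$, and to each other neighbor with probability $\frac1{2d}$.
\end{definition}

Periodic fields are included by applying a uniform random shift. The last $d-1$ coordinates of an axial walk perform a symmetric random walk independent of the field. Translating the field by them therefore gives a reversible environment, with $\theta$ the shift by $e_1$. The first coordinate is an irreducible walk in this environment, with $b=b_0$ and
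\begin{equation*}
\alpha_{\pm1}(\eta,\eta')=\one_{\{\eta'=\eta\}}\frac{1/d\pm b(\eta)}{2P(\eta,\{\eta\})},\qquad\alpha_0=1-\alpha_1-\alpha_{-1}.
\end{equation*}
By Theorem \ref{TheoremLLN}, every axial walk has a deterministic velocity $se_1$.

\begin{theorem}[Speed limits]\label{TheoremLimits}
Consider an irreducible birth and death chain in a reversible environment, or an axial walk on $\Z^d$. If $b\geq0$, then
\begin{equation*}
\Big(\int\frac{d\mu}{b}\Big)^{-1}\leq s\leq\int b\,d\mu.
\end{equation*}
If $b>0$ almost everywhere, the upper bound is attained if and only if $\mu$ is invariant for $\Pi$.
\end{theorem}

For frozen environments on $\Z$ taking only the values $\frac12$ and $p$, the upper bound is due to Procaccia and Rosenthal \cite{PR12}. It can fail on $\Z^d$ when the transverse probabilities are also random \cite{Sab04}. The next statement shows that neither bound can be improved.

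\begin{corollary}[Optimal rearrangements in higher dimensions]\label{CorollaryOptimal}
Let $d\geq2$ and $\beta_1,\dots,\beta_n\in(0,1/d)$. Consider all axial walks for which $b_0$ has law $\frac1n\sum_i\delta_{\beta_i}$. Their largest speed is the arithmetic mean of the $\beta_i$, attained exactly when $b_{x+2e_1}=b_x$ almost surely for all $x$. The infimum of their speeds is the harmonic mean of the $\beta_i$. It is approached by the fields that depend only on $x_1$ and repeat the greedy ordering of $m$ copies of each $\beta_i$, as $m\to\infty$.
\end{corollary}

There are three steps in the proof of Theorem \ref{TheoremLLN}. The first is an $L^2$ bound for the law of the environment at the times when the walk reaches a new maximum. By reversibility, this norm counts the common record points of a walk run forward in time and a walk run backward in time, and two such walks have at most one. The second step iterates the bound across scales, to show that almost surely few records take place in a given set of small measure. The third is a classical decomposition from ergodic theory. In the absence of an invariant density it confines the walker to sets of small measure for almost all of its time, so that the walker makes few records.

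Running a reversible process in both time directions is an idea familiar from reflection positivity and from \cite{LZ88}. The second step uses a stopping rule of Calder\'on--Zygmund type. Theorem \ref{TheoremLimits} comes from a skew-symmetry similar to the one used for incompressible flows in \cite{AM91}.

\begin{remark}
The speed of a cyclic chain is unchanged when the environment is reflected \cite{HHR23}. Blondel \cite{Blo22}, following \cite{ABF16}, proved the corresponding symmetry for a class of walks in reversible environments, assuming a law of large numbers. Theorem \ref{TheoremLLN} supplies that assumption whenever the walks are irreducible. On the other hand, it gives no rate of convergence, and it does not decide which of (i) and (ii) holds when the drift takes both signs.
\end{remark}

\section{Proof of Theorem \ref{TheoremLLN}}

Inner products and norms refer to $\mu$. The operator $P$ is a self-adjoint contraction of $L^2(\mu)$ and commutes with the unitary operator $U$. Given the history up to time $u$, the process $(\xi_{u+t},X_{u+t}-X_u)_{t\geq0}$ is distributed as $(\xi_t,X_t)_{t\geq0}$ started from $\eta_0=\xi_u$. We refer to this as the Markov property. Since $|X_t|\leq Rt$, we have
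\begin{equation}\label{eqAC}
\PP(\xi_t\in B)\leq(2Rt+1)\mu(B).
\end{equation}
In particular, $\xi$ almost surely avoids any given null set.

\begin{definition}
A time $t\geq1$ is a record if $X_t>X_u$ for all $0\leq u<t$. Let $N_T(A)$ be the number of records $t\leq T$ with $\xi_t\in A$, and let $N_T:=N_T(\Omega)$. For bounded $\phi\geq0$, define the functions $W_t\phi$ and $V_t\phi$ by requiring that, for all bounded $h$,
\begin{equation*}
\langle W_t\phi,h\rangle=\E\big[\phi(\xi_0)h(\xi_t)\big],\qquad
\langle V_t\phi,h\rangle=\E\big[\phi(\xi_0)h(\xi_t)\one_{\{t\text{ is a record}\}}\big].
\end{equation*}
Finally, put $G_L:=V_1+\dots+V_L$.
\end{definition}

These functions exist and are bounded by (\ref{eqAC}). The operator $W_1$ extends to a positive contraction of $L^1(\mu)$ with adjoint $\Pi$, and $W_t=W_1^t$. Observe also that $N_T\leq M_T\leq RN_T$.

\begin{lemma}[Neveu decomposition, {\cite[Theorem 3.4.6]{Kre85}}]\label{LemmaNeveu}
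Let $W$ be a positive contraction of $L^1(\mu)$. There are nonnegative functions $\pi\in L^1(\mu)$ and $h\in L^\infty(\mu)$, and integers $0\leq k_1<k_2<\cdots$, such that
\begin{equation*}
W\pi=\pi,\qquad\{h>0\}=\{\pi=0\},\qquad\Big\|\sum_{j\geq1}(W^*)^{k_j}h\Big\|_\infty<\infty.
\end{equation*}
\end{lemma}

Reversibility enters through the next lemma, whose proof takes up most of this section.

\begin{lemma}\label{LemmaRare}
For each $\delta\in(0,1)$ there is a constant $C=C(\delta,R)$ such that, for every measurable $A\subset\Omega$,
\begin{equation*}
\E\Big[\limsup_{T\to\infty}\frac{N_T(A)}{T}\Big]\leq104\,\delta+C\mu(A).
\end{equation*}
\end{lemma}

Let us first deduce the theorem from these two statements.

\begin{proof}[Proof of Theorem \ref{TheoremLLN}]
Apply Lemma \ref{LemmaNeveu} to $W_1$. For bounded $f$, the strong law for martingales with bounded increments gives $\frac1T\sum_{t<T}(f-\Pi f)(\xi_t)\to0$. Hence the time averages of $h$ and of $\Pi^kh$ differ by $o(1)$ for each fixed $k$. It follows that almost surely, for every $r\geq1$,
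\begin{equation*}
\limsup_{T\to\infty}\frac1T\sum_{t<T}h(\xi_t)\leq\frac1r\Big\|\sum_{j=1}^r\Pi^{k_j}h\Big\|_\infty.
\end{equation*}
The right side tends to $0$ as $r\to\infty$. Therefore $\xi$ visits $\{h>\varepsilon\}$ with frequency zero, for each $\varepsilon>0$. Apply Lemma \ref{LemmaRare} to $A=\{0<h\leq\varepsilon\}$, and let first $\varepsilon$ and then $\delta$ tend to $0$. We obtain
\begin{equation*}
N_T(\{\pi=0\})=o(T)\qquad\text{almost surely}.
\end{equation*}

Let $\mathcal E$ be the event that $\pi(\xi_t)=0$ for all $t\geq 0$. On $\mathcal E$ we have $X_T\leq RN_T=o(T)$. Replacing $\theta$ by $\theta^{-1}$ and $\alpha_z$ by $\alpha_{-z}$ changes $X$ into $-X$ and leaves $\xi$ unchanged. Thus $X_T/T\to0$ almost surely on $\mathcal E$. If $\pi=0$ almost everywhere, this proves that $s=0$.

Otherwise, normalize $\pi$ to have integral $1$. The chain $\xi$ started from $\pi\,d\mu$ is stationary. By Birkhoff's theorem, $\frac1T\sum_{t<T}b(\xi_t)$ converges almost surely for $\mu$-almost every starting point in $\{\pi>0\}$. By the Markov property and (\ref{eqAC}), it also converges almost surely on the complement of $\mathcal E$. Since $X_T-\sum_{t<T}b(\xi_t)$ is a martingale with bounded increments, $X_T/T$ converges there to the same limit. This proves that $s$ exists.

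Now assume irreducibility. Since $\langle\pi,\Pi\one_{\{\pi=0\}}\rangle=0$, the set $B=\{\pi>0\}$ satisfies $\Pi\one_B\geq\one_B$. There are two cases.
\begin{itemize}
\item If $\mu(B)=1$, the stationary chain is ergodic because all its invariant sets are trivial. Hence $s=\int b\,\pi\,d\mu$.
\item If $\mu(B)=0$, then $s=0$ and $h>0$ almost everywhere. An invariant probability density $\pi'$ would satisfy $\langle\pi',\Pi^{k_j}h\rangle=\langle\pi',h\rangle>0$ for all $j$, which contradicts the boundedness of $\sum_j\Pi^{k_j}h$.\qedhere
\end{itemize}
\end{proof}

The proof of Lemma \ref{LemmaRare} rests on the following inequality.

\begin{lemma}[Crossing inequality]\label{LemmaCrossing}
For every bounded $\phi\geq0$ and every integer $L\geq1$,
\begin{equation*}
\|G_L\phi\|_2^2\leq\sum_{u=2}^{2L}\ \sum_{|y|<RL}\langle\phi,P^uU^y\phi\rangle.
\end{equation*}
In particular, $\|G_L1\|_2\leq2\sqrt R\,L$.
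\end{lemma}

\begin{proof}
From each space-time point $a=(x,u)\in\Z^2$ start two walks, all of them conditionally independent given the environment. The forward walk follows Definition \ref{DefWalk}. The backward walk moves from $y$ at time $t$ to $y+z$ at time $t-1$ with probability $\alpha_z(\theta^y\eta_t,\theta^y\eta_{t-1})$. Let $\Gamma(a)$ be the set of space-time points at which the forward walk, during its first $L$ steps, arrives strictly to the right of all its previous positions. Define $\Gamma'(a)$ in the same way for the backward walk. Write $\phi_a=\phi(\theta^x\eta_u)$ and $o=(0,0)$, and set
\begin{equation*}
F:=\sum_a\phi_a\one_{\{o\in\Gamma(a)\}},\qquad F':=\sum_a\phi_a\one_{\{o\in\Gamma'(a)\}}.
\end{equation*}

The law of this construction is invariant under translations of $\Z^2$. Translating the term indexed by $a$ by $-a$ gives, for bounded $h$,
\begin{equation*}
\E[Fh(\eta_0)]=\E\Big[\phi(\eta_0)\sum_{(x,t)\in\Gamma(o)}h(\theta^x\eta_t)\Big]=\langle G_L\phi,h\rangle.
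\end{equation*}
Thus $\E[F\mid\eta_0]=G_L\phi(\eta_0)$. By reversibility $(\eta_{-t})$ has the same law as $(\eta_t)$, so $\E[F'\mid\eta_0]=G_L\phi(\eta_0)$ as well.

The variable $F$ depends only on $(\eta_t)_{t\leq0}$ and the auxiliary randomness of the forward walks. The variable $F'$ depends only on $(\eta_t)_{t\geq0}$ and that of the backward walks. Since $\eta$ is Markov, $F$ and $F'$ are conditionally independent given $\eta_0$. Translating by $-a$ once more, we find
\begin{align*}
\|G_L\phi\|_2^2=\E[FF']&=\sum_{a,a'}\E\big[\phi_a\phi_{a'}\one_{\{o\in\Gamma(a)\cap\Gamma'(a')\}}\big]\\
&=\sum_{c\in\Z^2}\E\big[\phi_o\phi_c\,|\Gamma(o)\cap\Gamma'(c)|\big].
\end{align*}
On $\Gamma(o)$ the space coordinate is a strictly increasing function of time, and on $\Gamma'(c)$ it is a strictly decreasing one. Hence $|\Gamma(o)\cap\Gamma'(c)|\leq1$. If $c=(y,u)$ and $(x,t)$ is a common point, then $t$ and $u-t$ lie in $[1,L]$, while $x$ and $x-y$ lie in $[1,RL]$. This forces $2\leq u\leq2L$ and $|y|<RL$. Finally, $\E[\phi_o\phi_c]=\langle\phi,P^uU^y\phi\rangle$.
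\end{proof}

The crossing inequality already gives $\E N_T(A)\leq2T\sqrt{R\mu(A)}$. To obtain an almost sure statement we will iterate it, and for this we need nested partitions of space.

Replace $\Omega$ by its product with the group $\varprojlim\Z/8^i\Z$, equipped with Haar measure. Let $\theta$ add $1$ to the new coordinate, let $P$ leave it fixed, and let the $\alpha_z$ and the set $A$ ignore it. This is again a reversible environment, and the law of $(N_T(A))_{T\geq1}$ is unchanged. For the rest of this section we work on the enlarged space.

Let $a_i(\eta)\in\{0,\dots,8^i-1\}$ be the new coordinate modulo $8^i$. The \textit{$i$-block} of $\eta$ is the set $\{\theta^x\eta:0\leq a_i(\eta)+x<8^i\}$. The $i$-blocks partition $\Omega$, and for $i\geq1$ each is a union of eight $(i-1)$-blocks. Let $Q_if(\eta)$ be the average of $f$ over the $i$-block of $\eta$. The $Q_i$ are the conditional expectations with respect to a decreasing sequence of $\sigma$-fields, with $Q_0=I$. Moreover, $Q_i$ commutes with $P$ and with $U^{8^i}$. We write
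\begin{equation*}
\|f\|_{(i)}:=\|Q_if\|_2.
\end{equation*}

\begin{lemma}\label{LemmaBlocks}
Let $\ell=8^i$ and let $\phi\geq0$ be bounded.
\begin{enumerate}[(a)]
\item If $r\geq1$ is an integer and $t\leq r\ell$, then $\|W_t\phi\|_{(i)}\leq3Rr\|\phi\|_{(i)}$ and $Q_iW_t1\leq3Rr$.
\item If $Q_i\one_D\leq\kappa$, then $\|\one_DG_{2\ell}\phi\|_{(i)}\leq5R\ell\sqrt\kappa\,\|\phi\|_{(i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\geq0$ be bounded and constant on $i$-blocks. Since $|X_t|\leq Rr\ell$, we have $h(\xi_t)\leq\sum_{|q|\leq Rr}h(\theta^{q\ell}\eta_t)$. Multiplying by $\phi(\eta_0)$ and taking expectations shows that
\begin{equation*}
Q_iW_t\phi\leq\sum_{|q|\leq Rr}U^{q\ell}P^tQ_i\phi.
\end{equation*}
Both claims in (a) follow.

For (b), covering an interval by blocks gives
\begin{equation*}
\sum_{|y|<2R\ell}U^y\phi\leq\ell\sum_{|q|\leq2R}U^{q\ell}Q_i\phi.
\end{equation*}
The right side is constant on $i$-blocks, and remains so after applying $P^u$. Lemma \ref{LemmaCrossing} therefore gives
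\begin{equation*}
\|G_{2\ell}\phi\|_2^2\leq4\ell^2(4R+1)\|\phi\|_{(i)}^2\leq(5R\ell)^2\|\phi\|_{(i)}^2.
\end{equation*}
By the Cauchy--Schwarz inequality, $(Q_i(\one_Dg))^2\leq\kappa\,Q_i(g^2)$ for every $g$. Hence $\|\one_Dg\|_{(i)}\leq\sqrt\kappa\|g\|_2$, and (b) follows.
\end{proof}

From now on fix $\delta\in(0,1)$. Choose $\kappa\in(0,1)$, depending only on $\delta$ and $R$, such that $K:=\kappa^{-1/2}$ satisfies
\begin{equation}\label{eqK}
(1+K)^\delta\geq34R.
\end{equation}

\begin{definition}
Let $D,H\subset\Omega$. A pair of times $1\leq u<t$ is $(D,H)$-dense if $\xi_u,\xi_t\in H$ and the interval $[u,t]$ contains at least $\delta(t-u+1)$ records $v$ with $\xi_v\in D$.
\end{definition}

\begin{lemma}\label{LemmaDense}
Let $\ell=8^i\leq T=8^k$ and $\lambda\geq0$. Suppose that $Q_i\one_D\leq\kappa$ and that $H$ is a measurable union of $i$-blocks. Then the expected number of $(D,H)$-dense pairs with $t\leq T$ and $t-u\geq\lambda\ell$ is at most
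\begin{equation*}
C_0\,2^{-\lambda}\,T^2\mu(H),
\end{equation*}
where $C_0$ depends only on $\delta$ and $R$.
\end{lemma}

\begin{proof}
Let $\chi_v$ be the indicator that $v$ is a record and $\xi_v\in D$. For $m\geq0$ define
\begin{equation*}
Y_m:=\ell^{-m}\sum\one_H(\xi_{t_0})\one_H(\xi_{t_{m+1}})\prod_{w=1}^m(1+K\chi_{t_w}),
\end{equation*}
where the sum is over all sequences with $1\leq t_0\leq T$ and $1\leq t_{w+1}-t_w\leq2\ell$ for $0\leq w\leq m$. Consider the positive operator
\begin{equation*}
\mathcal L\phi:=\frac1\ell\sum_{t=1}^{2\ell}\big(W_t\phi+K\one_DV_t\phi\big).
\end{equation*}
Lemma \ref{LemmaBlocks} gives $\|\mathcal L\phi\|_{(i)}\leq(12R+5R)\|\phi\|_{(i)}$ for bounded $\phi\geq0$. A record at time $t_w$ is also a record of the walk restarted at time $t_{w-1}$. Thus the Markov property yields
\begin{equation*}
\E Y_m\leq\ell\sum_{u=1}^T\big\langle\mathcal L^{m+1}(\one_HW_u1),\one_H\big\rangle.
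\end{equation*}
Since $H$ is a union of $i$-blocks, $\langle g,\one_H\rangle\leq\|g\|_{(i)}\mu(H)^{1/2}$ for every $g$. For the same reason, Lemma \ref{LemmaBlocks}(a) with $r=T/\ell$ gives $\|\one_HW_u1\|_{(i)}\leq3R(T/\ell)\mu(H)^{1/2}$. Therefore
\begin{equation}\label{eqY}
\E Y_m\leq3R\,(17R)^{m+1}\,T^2\mu(H).
\end{equation}

Now take a dense pair $(u,t)$ with $t\leq T$ and $\lfloor(t-u-1)/\ell\rfloor=m$. The windows $I_w=(u+(w-1)\ell,u+w\ell]$, $1\leq w\leq m$, lie strictly between $u$ and $t$. They cover all but at most $2\ell$ of the times in $[u,t]$. Hence the numbers $\nu_w:=\sum_{v\in I_w}\chi_v$ satisfy $\sum_w\nu_w\geq(\delta m-2)\ell$.

Every sequence with $t_0=u$, $t_{m+1}=t$ and $t_w\in I_w$ appears in $Y_m$. Using $1+Kx\geq(1+K)^x$ on $[0,1]$ and (\ref{eqK}), we see that these sequences contribute
\begin{equation*}
\prod_{w=1}^m\Big(1+K\frac{\nu_w}{\ell}\Big)\geq(1+K)^{\delta m-2}\geq\frac{(34R)^m}{(1+K)^2}.
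\end{equation*}
Different pairs use different sequences. By (\ref{eqY}), the expected number of dense pairs with this value of $m$ is at most $51R^2(1+K)^22^{-m}T^2\mu(H)$. The condition $t-u\geq\lambda\ell$ implies $m\geq\lambda-1$, and summing over these $m$ proves the lemma.
\end{proof}

It matters that this bound is linear in $\mu(H)$, because that is what allows us to sum it over all scales.

\begin{proof}[Proof of Lemma \ref{LemmaRare}]
Put $f_i:=Q_i\one_A$. Let $T=8^k$, with $k$ large enough that $2^k\delta\geq1$. We call a record $t\leq T$ with $\xi_t\in A$ \textit{crowded} if $f_k(\xi_t)>\kappa/2$, and \textit{sparse} otherwise.

The number of crowded records is at most
\begin{equation}\label{eqCrowded}
\frac2\kappa\sum_{t=1}^Tf_k(\xi_t)\leq\frac{2}{\kappa T}\sum_{t=1}^T\ \sum_{|x|\leq(R+1)T}\one_A(\theta^x\eta_t).
\end{equation}
By the ergodic theorem for $\Z^2$-actions, the averages of $\one_A(\theta^x\eta_t)$ over these boxes converge almost surely to a random variable $\bar A$ with mean $\mu(A)$. So (\ref{eqCrowded}) is at most $(8R\bar A/\kappa+o(1))T$. We will show that almost surely, for all large $k$, there are at most $13\delta T$ sparse records.

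The \textit{level} of a sparse record $t$ is the least $i$ such that $f_{i'}(\xi_t)\leq\kappa$ for all $i\leq i'\leq k$. It lies in $[1,k]$, because $f_0(\xi_t)=1$. For $1\leq i\leq k$ let $D_i:=A\cap\{f_i\leq\kappa\}$, and let $H_{i,k}$ be the union of the $i$-blocks that meet $\{f_{i-1}-f_k>\kappa/2\}$. Then $Q_i\one_{D_i}\leq\kappa$, and
\begin{itemize}
\item a sparse record $t$ of level at most $i$ has $\xi_t\in D_i$;
\item a sparse record $t$ of level exactly $i$ has $\xi_t\in H_{i,k}$.
\end{itemize}
The set $\{f_{i-1}-f_k>\kappa/2\}$ is a union of $(i-1)$-blocks, so Chebyshev's inequality gives $\mu(H_{i,k})\leq32\kappa^{-2}\|f_{i-1}-f_k\|_2^2$. The differences $f_{i-1}-f_i$ are orthogonal, and their squared norms have sum at most $1$. Hence, for each $j\geq0$,
\begin{equation}\label{eqSquare}
\sum_{k>j}\mu(H_{k-j,k})\leq32\kappa^{-2}(j+1).
\end{equation}

For $0\leq j<k$ let $n_j:=\lceil\delta4^{-j}T\rceil$. Our condition on $k$ ensures that $n_j\leq2\delta4^{-j}T$. Let $B_{j,k}$ be the event that there are at least $n_j^2$ pairs which are $(D_{k-j},H_{k-j,k})$-dense and satisfy $t\leq T$ and $t-u\geq n_j$. Since $n_j\geq\delta2^j8^{k-j}$, Lemma \ref{LemmaDense} and Markov's inequality give
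\begin{equation*}
\PP(B_{j,k})\leq C_0\,\delta^{-2}\,16^j\,2^{-\delta2^j}\mu(H_{k-j,k}).
\end{equation*}
By (\ref{eqSquare}), this is summable over $j$ and $k$ together. By the Borel--Cantelli lemma, almost surely none of $B_{0,k},\dots,B_{k-1,k}$ occurs once $k$ is large enough.

Fix such a $k$. We count the sparse records in stages $j=0,\dots,k-1$. At the start of stage $j$ there will be at most $2^j$ disjoint \textit{active} intervals. Every sparse record not yet counted will lie in one of them and have level at most $k-j$. Initially the only active interval is $[1,T]$. At stage $j$ we examine the sparse records of level $k-j$ in each active interval $I$.
\begin{itemize}
\item If there are fewer than $3n_j$ of them, count them individually and keep $I$ active.
\item Otherwise, form the $n_j^2$ pairs $(u,t)$ with $u$ among the first $n_j$ of them and $t$ among the last $n_j$. Each pair has $t-u\geq n_j$ and $\xi_u,\xi_t\in H_{k-j,k}$. Since $B_{j,k}$ does not occur, some pair $(u,t)$ is not dense. Then $[u,t]$ contains at most $\delta(t-u+1)$ sparse records of level at most $k-j$. Count these together, and replace $I$ by the at most two components of $I\setminus[u,t]$. At most $2n_j$ records of level $k-j$ remain in these components, and we count them individually.
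\end{itemize}
The stated properties then hold at the start of the next stage, and after the last stage all sparse records have been counted. The removed intervals $[u,t]$ are disjoint, so the records counted together number at most $\delta T$. Those counted individually number at most
\begin{equation*}
\sum_{j=0}^{k-1}2^j\cdot3n_j\leq6\delta T\sum_{j\geq0}2^{-j}=12\delta T.
\end{equation*}

We have shown that $\limsup_k8^{-k}N_{8^k}(A)\leq13\delta+8R\bar A/\kappa$ almost surely. Since $N_T(A)$ is nondecreasing in $T$, the limit superior over all $T$ is at most eight times larger. Taking expectations proves the lemma with $C=64R/\kappa$.
\end{proof}

\section{Proof of Theorem \ref{TheoremSlow}}

A walk with many records has many pairs of nearby records, and the crossing inequality bounds the number of such pairs.

\begin{proof}[Proof of Theorem \ref{TheoremSlow}]
Let $Z$ be the number of pairs of records $u<t$ with $u\leq T$ and $t\leq u+\ell$. Divide $[1,T]$ into at most $2T/\ell$ intervals of length at most $\ell$. The Cauchy--Schwarz inequality, applied to the numbers of records in these intervals, gives
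\begin{equation*}
N_T^2\leq\frac{2T}{\ell}\,(T+2Z).
\end{equation*}
Let $g(\eta):=\E[N_\ell\mid\eta_0=\eta]$. Then $0\leq g\leq\ell$, so $\|g\|_2^2\leq\ell\,\E M_\ell$. By the Markov property and Lemma \ref{LemmaCrossing},
\begin{equation*}
\E Z\leq\langle G_T1,g\rangle\leq2T\sqrt{R\,\ell\,\E M_\ell}.
\end{equation*}
Together with $M_T\leq RN_T$, these two estimates prove the inequality.

For an irreducible walk $\E M_T/T\to\max(s,0)$, by Theorem \ref{TheoremLLN} and bounded convergence. At a parameter where $s=0$ we can therefore fix $\ell$ so that the right side of the inequality is less than a given $\varepsilon^2$. This remains true at nearby parameters, where letting $T\to\infty$ gives $s\leq R\varepsilon$. The same argument applies to $-X$.
\end{proof}

\section{Proof of Theorem \ref{TheoremLimits}}

In both models the kernel $\Pi$ has the form $\Pi f=Sf+b\,\nabla f$. For a birth and death chain,
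\begin{equation*}
S=\tfrac12P(U+U^{-1}),\qquad\nabla=\tfrac12P(U-U^{-1}).
\end{equation*}
For an axial walk, with $U_j$ the shift by $e_j$,
\begin{equation*}
S=\frac1{2d}\sum_{j=1}^d(U_j+U_j^{-1}),\qquad\nabla=\tfrac12(U_1-U_1^{-1}).
\end{equation*}
In each case $S$ is a self-adjoint contraction with $S1=1$, the operator $\nabla$ is skew-adjoint, and the two commute. In particular $W_1\phi=S\phi-\nabla(b\phi)$.

\begin{proof}[Proof of Theorem \ref{TheoremLimits}]
For $\lambda\in(0,1)$ let $\pi_\lambda:=(1-\lambda)\sum_{t\geq0}\lambda^tW_t1$. This is a probability density, and it is bounded by (\ref{eqAC}). Theorem \ref{TheoremLLN} gives $\E X_t/t\to s$. Since Ces\`aro convergence implies Abel convergence,
\begin{equation*}
s_\lambda:=\int b\,\pi_\lambda\,d\mu=(1-\lambda)\sum_{t\geq0}\lambda^t\,\E[X_{t+1}-X_t]\longrightarrow s\qquad\text{as }\lambda\uparrow1.
\end{equation*}
The equation $\pi_\lambda-\lambda W_1\pi_\lambda=1-\lambda$ can be rewritten as
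\begin{equation*}
\pi_\lambda-1=-\lambda(I-\lambda S)^{-1}\nabla(b\pi_\lambda).
\end{equation*}
The operator $(I-\lambda S)^{-1}\nabla$ is skew-adjoint, so $\langle b\pi_\lambda,\pi_\lambda-1\rangle=0$. That is,
\begin{equation}\label{eqSkew}
\int b\,\pi_\lambda^2\,d\mu=s_\lambda,\qquad\text{and hence}\qquad\int b\,(\pi_\lambda-1)^2\,d\mu=\int b\,d\mu-s_\lambda.
\end{equation}
Since $b\geq0$, we get $0\leq s_\lambda\leq\int b\,d\mu$. If $1/b$ is integrable, the Cauchy--Schwarz inequality gives $1=(\int\pi_\lambda\,d\mu)^2\leq s_\lambda\int b^{-1}d\mu$. Both bounds follow on letting $\lambda\uparrow1$.

If $\mu$ is invariant, then $\pi_\lambda=1$ and $s=\int b\,d\mu$. Conversely, suppose that $b>0$ almost everywhere and $s=\int b\,d\mu$. By (\ref{eqSkew}), $\pi_\lambda\to1$ in measure, and hence in $L^1(\mu)$ by Scheff\'e's lemma. Passing to the limit in $\pi_\lambda-\lambda W_1\pi_\lambda=1-\lambda$ gives $W_1 1=1$.
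\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollaryOptimal}]
Since $W_11=1-\nabla b$, the measure $\mu$ is invariant exactly when $b_{x+2e_1}=b_x$ almost surely for all $x$. A uniform random shift of the field $b_x=\beta_{1+(x_2\bmod n)}$ has this property and the required marginal. This proves the statement about the largest speed.

If the field depends only on $x_1$ and has period $N$, the first coordinate is a cyclic birth and death chain with $p_i=(1+db_i)/2$, slowed down by the factor $d$. Put $\rho_i=(1-p_i)/p_i<1$. After expanding a geometric series, the speed formula of \cite{HHR23} reads
\begin{equation*}
\frac1{ds}=1+\frac2N\sum_{i=1}^N\sum_{k\geq1}\rho_{i+1}\cdots\rho_{i+k}.
\end{equation*}
The greedy ordering lists the entries of odd rank in increasing order and then those of even rank in decreasing order. For $m$ copies of each $\beta_i$ it has period $N=mn$ and consists of at most $2n$ constant stretches. Thus, for fixed $k$, the proportion of windows of length $k$ that are not constant tends to $0$ as $m\to\infty$. Since $1+2\sum_{k\geq1}\rho^k=1/(2p-1)$ when $\rho=(1-p)/p<1$, dominated convergence gives $1/s\to\frac1n\sum_{i=1}^n1/\beta_i$. By Theorem \ref{TheoremLimits}, no axial walk with this marginal has speed below the harmonic mean.
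\end{proof}

\end{document}
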